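# Linear instability of viscoelastic pipe flow at every Reynolds number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Hagen–Poiseuille flow of a dilute Oldroyd-B fluid with solvent fraction $0.999\le\beta<1$. We prove that it is linearly unstable whenever the Weissenberg number $W$ and the Reynolds number $R$ satisfy $W\ge C(\beta)(1+R)^{1/3}$. This includes creeping flow, $R=0$, which has generally been expected to be stable. For large $R$, it establishes the unstable side of a scaling law found numerically in [8].The growing mode is attached to the critical point of the velocity profile. We construct it by inner–outer gluing, using a resolvent bound in which the singularity at an elastic critical layer is saturated at the viscous scale, and we determine its eigenvalue to leading order.

## 1. Introduction

A small amount of dissolved polymer can change the stability of a flow completely. If the streamlines are curved, elastic hoop stresses cause instability even without inertia [13]. A straight pipe has no such mechanism, and its laminar flow was long believed to be linearly stable [14].

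We work with the Oldroyd-B system in the pipe $\{r<1\}$, with cylindrical coordinates $(r,\phi,z)$:
$$
\begin{aligned}
R(\partial_t v+v\cdot\nabla v)+\nabla p&=\beta\Delta v+\frac{1-\beta}{W}\operatorname{div}\mathsf C,\qquad \operatorname{div}v=0,\qquad v|_{r=1}=0,\\
\partial_t\mathsf C+v\cdot\nabla \mathsf C-(\nabla v)\mathsf C-\mathsf C(\nabla v)^T&=-\frac1W(\mathsf C-I).
\end{aligned}\tag{1.1}
$$
Here $\mathsf C$ is the symmetric conformation tensor, $(\nabla v)_{ij}=\partial_jv_i$, $R\ge0$, $W>0$ and $0<\beta<1$. Hagen–Poiseuille flow is the steady solution
$$
v=U(r)e_z,\quad U=1-r^2,\quad p=-4z,\qquad
\bar{\mathsf C}_{rr}=\bar{\mathsf C}_{\phi\phi}=1,\quad \bar{\mathsf C}_{rz}=-2Wr,\quad \bar{\mathsf C}_{zz}=1+8W^2r^2 .\tag{1.2}
$$
By a *mode* with wavenumber $k>0$ and *eigenvalue* $\lambda$ we mean a non-zero solution of the linearization of (1.1) at (1.2) which is proportional to $e^{ikz+\lambda t}$, axisymmetric without swirl, and smooth in the closed pipe.

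In 2018, Garg, Chaudhary, Khalid, Shankar and Subramanian [8] computed a growing "centre mode", which travels at nearly the maximal speed of the flow. The extensive computations in [6] found it only for $R$ above about $63$. This leaves the following question.

> **(Q) Can one prove that viscoelastic pipe flow is linearly unstable? Is inertia necessary?**

We give two results.

**(I)** For dilute solutions, the flow is unstable at every $R\ge0$ once $W\gtrsim(1+R)^{1/3}$. In particular, inertia is not necessary.

**(II)** The centre mode has an explicit asymptotic eigenvalue. Its stability is decided by one complex number $\Gamma(\beta)$, which does not depend on $R$ or $k$.

### 1.1. Instability with and without inertia

**Theorem 1.1.** *Let $0.999\le\beta<1$. There is $C=C(\beta)$ such that, for all*
$$R\ge0,\qquad W\ge C(1+R)^{1/3},$$
*the flow (1.2) has a mode with $\Re\lambda\ge 1/(CW)$.*

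In terms of the elasticity number $E=W/R$, the onset reported in [6, 8] is $R\sim E^{-3/2}$ as $E\to0$. This is the same as $W\sim R^{1/3}$. We do not prove stability below this range.

The constant $C$ is not explicit, and we expect it to be large, since the small parameter in the proof is the reciprocal of a logarithm. The theorem therefore does not conflict with computations showing stability of creeping flow at moderate $W$.

The proof uses the strategy of Albritton and Beekie [1] for passive scalars in shear flows. They treat a neighbourhood of each critical point of the shear on its own scale. Elsewhere, they compare the viscous resolvent with the inviscid one after saturating its singularity at the local viscous length.

In our problem the critical point is the axis. Away from it, the polymer tension dominates viscosity, except in a critical layer where the disturbance resonates with elastic waves. We show that the outer response to a pressure gradient is the integral of a saturated inviscid resolvent, and hence a large logarithm $L$. The inner problem has an exact neutral solution. Coupling to the outer region moves its eigenvalue by an amount of order $1/(WL)$, and we compute the direction.

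### 1.2. Asymptotic description of the centre mode

Set
$$
\varepsilon=\frac{1-\beta}{\beta},\qquad M=\min\Big\{kW,\ \frac Wk,\ \frac{kW^2}{R}\Big\},
$$
$$
T=\min\Big\{kW,\frac{4W}{k}\Big\},\qquad S=\frac{8(1-\beta)kW^2}{R},\qquad
L=\log\frac{T}{|1-T/S|+T^{-1/3}},\tag{1.3}
$$
with $1/R=\infty$ if $R=0$. For fixed $\beta$ and large $M$,
$$\log M-O(1)\le L\le\tfrac43\log M+O(1).$$

**Assumption 1.2.** *Either (a) $R\le4(1-\beta)W$, or (b) $kW\le R^{2/3}$.*

The inner region is governed by the operator
$$
\mathcal An=(\nu_0n')'+\frac{2\varepsilon}{q_0}n'-i\varepsilon\frac{2x+i}{q_0^2}\,n,\qquad
q_0=x+i,\quad \nu_0=1+\frac{i\varepsilon}{q_0},\quad x\ge0 .\tag{1.4}
$$
The transposed equation is
$$
(\nu_0h')'-\Big(\frac{2\varepsilon}{q_0}h\Big)'-i\varepsilon\frac{2x+i}{q_0^2}\,h=0 .\tag{1.5}
$$
In the variable $\sqrt x$, infinity is an irregular singular point of (1.5) of rank one, with distinct characteristic values $\pm2\sqrt{2i\varepsilon}$. Hence there is a basis of solutions asymptotic to a power of $x$ times $\exp(\pm2\sqrt{2i\varepsilon x})$; see [15, Chapter 7]. Let $h$ be the decaying one, so that $|h|+|h'|=O(e^{-c\sqrt x})$. Define
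$$
I_0=\int_0^\infty h\,dx,\qquad I_1=\int_0^\infty\frac{2x+i}{q_0^2}\,h\,dx,\qquad \Gamma(\beta)=\frac{2iI_0}{I_1}.\tag{1.6}
$$

**Theorem 1.3.** *Let $\beta\in(0,1)$ be such that $I_1\ne0$, and let $Q>|\Gamma(\beta)|$. Suppose that Assumption 1.2 holds and that $M$ is sufficiently large, depending only on $\beta$ and $Q$. Then exactly one eigenvalue with wavenumber $k$ lies in the disc $|\lambda+ik|\le Q/(WL)$. It satisfies*
$$
\lambda=-ik+\frac{\Gamma(\beta)+o(1)}{WL}\qquad\text{as }M\to\infty,\tag{1.7}
$$
*uniformly in $(k,W,R)$.*

**Proposition 1.4.** *If $0.999\le\beta<1$, then $I_1\ne0$ and $\Re\Gamma(\beta)>0$. Moreover, $2\varepsilon\log(1/\varepsilon)\,\Gamma(\beta)\to1$ as $\beta\to1$.*

It follows that every prescribed wavelength is unstable at large $W$.

**Corollary 1.5.** *Fix $0.999\le\beta<1$, $R\ge0$ and $k>0$. For all sufficiently large $W$ there is a growing mode with wavenumber $k$ and*
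$$\lambda=-ik+\frac{\Gamma(\beta)+o(1)}{W\log W}.$$
*Its radial velocity $u(r)$ can be normalized so that, uniformly in $0<r\le1$,*
$$\frac{u(r)}r=1-\frac{\log(1+Wr^2)}{\log W}+o(1).$$

### 1.3. Comparison with existing literature

The closest earlier works are the computations [6, 8] and the study of Dong and Zhang [7], who derive multi-layer asymptotic problems for the pipe centre mode and solve them numerically. In a plane channel, Khalid, Shankar and Subramanian [12] found numerically that the centre mode remains unstable at $R=0$ when $\beta$ exceeds about $0.99$. Kerswell and Page [11] studied that case by matched asymptotics. The review [5] describes this literature.

On the side of stability, Gorodtsov and Leonov [9] solved the eigenvalue problem for creeping plane Couette flow with $\beta=0$, and Renardy [17] gave a rigorous stability proof for that flow. To our knowledge, instability of (1.2) has not been proved before for any parameter values, and it has not been reported numerically at $R=0$.

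Two ingredients come from [1]. The first is the effective potential, together with the spectral gap inequality and the saturated sign multiplier used to control it. There they build on work of Jia [10] and Beekie, Chen and Jia [4]. The second is the construction of eigenfunctions by gluing at a critical point, which goes back to Albritton and Ożański [2]. The inviscid part of our outer equation is the elastic Rayleigh equation of [3, 16].

The matching here differs from that in [1], where the eigenfunctions are Gaussian and the outer region is negligible. Our inner solution does not decay, and the outer region determines the size of the growth rate.

### 1.4. Scales and mechanism

This subsection is heuristic and is not used in the proofs.

In the frame of the centreline, fluid at radius $r$ sees the frequency $kr^2$. Comparison with the relaxation rate $1/W$ gives the inner variable $x=kWr^2$. For $x\gg1/\varepsilon$ the tension $8(1-\beta)Wr^2$ dominates, and the velocity disturbance varies like $\log r$. This range ends at the first of three places:

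- the wall, $x=kW$;
- the radius $r=2/k$, that is, $x=4W/k$;
- the critical layer $x=S$, where the elastic wave speed $r\sqrt{8(1-\beta)W/R}$ equals $r^2$.

Viscosity gives the critical layer a width of order $S^{2/3}$ in $x$.

Suppose that the core has axial velocity $A$, growing at the rate $\mu/W$. In the range $1\ll x\ll1/\varepsilon$, the polymers exert the force density $8(1-\beta)\mu A/r^2$. This force points in the direction of the acceleration, so the core behaves like a body of negative mass. The outer fluid exerts a drag $4\pi\beta A/L$ per unit length. The balance
$$8\pi(1-\beta)\mu A\log(1/\varepsilon)=4\pi\beta A/L$$
gives $\mu=1/(2\varepsilon L\log(1/\varepsilon))>0$, in agreement with (1.7) and Proposition 1.4.

## 2. The outer response via resolvent bounds

In Sections 2 and 3, $\beta$ is fixed, Assumption 1.2 holds and $M$ is large. Implicit constants may depend on $\beta$, but not on $(k,W,R)$.

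### 2.1. The eigenvalue equation

Put
$$
\Lambda=kW,\qquad \kappa=\frac k{4W},\qquad \rho=\frac{R}{4\beta kW^2},\qquad x=\Lambda r^2,\qquad \lambda=-ik+\frac\mu W .
$$
We always assume $|\mu|\le1/2$. We have $T=\min\{\Lambda,1/\kappa\}$, $S=2\varepsilon/\rho$ and $M\approx\min\{T,S\}$. The two cases of Assumption 1.2 give
$$
\text{(a)}\quad\Lambda\le S/2,\qquad\qquad\text{(b)}\quad\kappa S^2\le16 .\tag{2.1}
$$
Define
$$
y=x+i\mu,\qquad q=y+i,\qquad \nu=1+\frac{i\varepsilon}q,\qquad V=\varepsilon\frac{2x+i}{q^2}-\rho .
$$
Neither $q$ nor $\nu$ vanishes for real $x$. Given a function $\psi(x)$, write
$$
\xi=\psi/y,\qquad N=y\psi'-\psi=y^2\xi',\qquad\text{so that}\quad N'=y\psi''.
$$
Finally, let
$$
\begin{aligned}
\mathcal P\psi&=(\nu x\psi'')'+\frac{2\varepsilon x}{q}\psi''-iVN-\kappa(\nu\psi)',\\
\mathcal Q\psi&=\nu\Big(\psi''-\frac{\kappa\psi}x\Big)+\frac{2\varepsilon}q(\psi'-i\psi)+i\rho\,\frac{y\psi}x .
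\end{aligned}\tag{2.2}
$$

**Lemma 2.1.** *The number $\lambda$ is an eigenvalue if and only if the equation*
$$
(\mathcal P\psi)'=\kappa\,\mathcal Q\psi\tag{2.3}
$$
*has a non-zero solution $\psi\in C^\infty[0,\Lambda]$ with $\psi(0)=\psi(\Lambda)=\psi'(\Lambda)=0$. The axial velocity, radial velocity and pressure of the mode are*
$$
w=\psi',\qquad u=-\frac{ikr}{2}\frac\psi x,\qquad p=-4i\beta W\,\mathcal P\psi .\tag{2.4}
$$

This reduction is exact. It is carried out in Appendix A.

### 2.2. The effective potential

Let $x_0\ge1$ be a constant, to be fixed in Proposition 2.3, and let
$$X=\{\xi\in H^2(x_0,\Lambda):\xi(\Lambda)=\xi'(\Lambda)=0\}.$$
In this section, integrals without limits are over $(x_0,\Lambda)$. With $\psi=y\xi$, the weak form of (2.3) is given by the bilinear form
$$
\begin{aligned}
B_\mu(\xi,\eta)=\int\Big\{&\nu x\psi''\eta''-\Big[\frac{2\varepsilon x}q\psi''-iVN-\kappa(\nu\psi)'\Big]\eta'+\kappa\psi'(\nu\eta)'\\
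&+\kappa\Big[\frac{\kappa\nu\psi}x-\frac{2\varepsilon}q(\psi'-i\psi)-i\rho\frac{y\psi}x\Big]\eta\Big\}\,dx .
\end{aligned}\tag{2.5}
$$
Its principal part is the symmetric form
$$
B^\circ(\xi,\eta)=D(\xi,\eta)+i\int\gamma\Big(\xi'\eta'+\frac\kappa x\xi\eta\Big),\qquad
D(\xi,\eta)=\int x^2\xi''\eta''+2\kappa x\xi'\eta'+\kappa^2\xi\eta,
$$
where
$$\gamma=2\varepsilon x-\rho x^2=2\varepsilon x(1-x/S).$$

The coefficient $\gamma$ vanishes at $S$. Following [1], we measure solutions with the *effective potential*
$$\omega=|\gamma|+x^{2/3}.$$
For $x\ge1$,
$$
\omega\approx\begin{cases}x,&x\le S/2,\\ |x-S|+S^{2/3},&S/2\le x\le2S,\\ x^2/S,&x\ge2S.\end{cases}\tag{2.6}
$$
Consequently,
$$
1+\rho x\lesssim x^{-2/3}\omega,\qquad \int_1^T\frac{dx}\omega\lesssim L,\qquad\int_1^\infty\frac{dx}\omega\lesssim\log S,\tag{2.7}
$$
$$
\int_1^\infty\Big(\frac{x^{2/3}}{\omega^2}+\frac{x^{4/3}}{\omega^3}+\frac{x^2(1+\rho x)^2}{\omega^4}\Big)dx\lesssim1 .\tag{2.8}
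$$
Let $J=[S-S^{2/3},S+S^{2/3}]$, with $J=\emptyset$ if $S=\infty$. Outside $J$ we have $\omega\approx|\gamma|$.

We equip $X$ with the norm
$$
\|\xi\|^2=\int e(\xi)^2,\qquad e(\xi)^2=x^2|\xi''|^2+(2\kappa x+\omega)|\xi'|^2+\Big(\kappa^2+\frac{\kappa\omega}x\Big)|\xi|^2 .
$$

**Lemma 2.2.** *With a constant independent of $x_0$ and $\mu$,*
$$|B_\mu(\xi,\eta)-B^\circ(\xi,\eta)|\lesssim\int x^{-1/3}e(\xi)e(\eta).$$

*Proof.* Insert $\psi'=y\xi'+\xi$ and $\psi''=y\xi''+2\xi'$ into (2.5). We have $\kappa\le1$ and
$$y,\,q=x+O(1),\qquad \nu=1+O(x^{-1}),\qquad \nu'=O(x^{-2}),\qquad Vy^2=\gamma+O(1+\rho x).$$
The difference of the two integrands is therefore bounded by a constant times
$$
x\big(|\xi''\eta''|+|\xi'\eta''|+|\xi''\eta'|\big)+(1+\rho x)\Big(|\xi'\eta'|+\frac\kappa x|\xi\eta|\Big)+\kappa\big(|\xi\eta'|+|\xi'\eta|\big).
$$
For the first group use $\omega^{-1/2}\le x^{-1/3}$, and for the second use (2.7). For the third write
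$$\kappa|\xi\eta'|=\omega^{-1/2}\cdot\sqrt{\kappa\omega/x}\,|\xi|\cdot\sqrt{\kappa x}\,|\eta'|,$$
and likewise with $\xi$ and $\eta$ exchanged. ∎

**Proposition 2.3** (Resolvent bound). *There is $x_0=x_0(\beta)$ such that, for large $M$ and every $F\in X'$, the problem $B_\mu(\xi,\cdot)=F$ has a unique solution $\xi\in X$. It is holomorphic in $\mu$, and $\|\xi\|\lesssim\|F\|_{X'}$.*

*Proof.* It suffices to show that
$$
\|\xi\|\lesssim\|B^\circ(\xi,\cdot)\|_{X'}\tag{2.9}
$$
with a constant independent of $x_0$, once $M$ is large in terms of $x_0$. Indeed, $B^\circ$ is bounded and symmetric, so (2.9) makes it an isomorphism from $X$ to $X'$. By Lemma 2.2, $B_\mu-B^\circ$ has norm $O(x_0^{-1/3})$. For large $x_0$, a Neumann series then proves the proposition.

In case (a) we have $\gamma\approx\omega$, so $|B^\circ(\xi,\bar\xi)|\gtrsim\|\xi\|^2$. This gives (2.9).

In case (b), we use the sign of $\gamma$, saturated at the width of the critical layer:
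$$
\chi=\max\Big\{-1,\min\Big\{1,\frac{S-x}{S^{2/3}}\Big\}\Big\},\qquad \eta(x)=-\int_x^\Lambda\chi\bar\xi'\,ds .
$$
Then $\eta\in X$ and $\gamma\chi\ge0$. Also $\eta=-\bar\xi$ for $x\ge2S$.

By (2.7), $|\xi|^2+|\eta|^2\lesssim\log S\,\|\xi\|^2$ pointwise. Hence, by (2.1),
$$
\int_{x\le2S}\Big(\kappa^2+\frac{\kappa\omega}x\Big)\big(|\xi|^2+|\eta|^2\big)\lesssim\kappa S\log S\,\|\xi\|^2=o(1)\|\xi\|^2 .\tag{2.10}
$$
Since $x^2|\chi'|^2\lesssim\omega$, it follows that $\|\eta\|\lesssim\|\xi\|$.

Next we claim the spectral gap inequality
$$
\int\omega|\xi'|^2\lesssim\int x^2|\xi''|^2+\gamma\chi|\xi'|^2 .\tag{2.11}
$$
Outside $J$, we have $\omega\approx\gamma\chi$. If $J$ meets $[x_0,\Lambda]$, then $J'=[S-2S^{2/3},S-S^{2/3}]$ is contained in $[x_0,\Lambda]$, and the fundamental theorem of calculus gives
$$
\int_{J\cap[x_0,\Lambda]}|\xi'|^2\lesssim\int_{J'}|\xi'|^2+S^{4/3}\int_{(J\cup J')\cap[x_0,\Lambda]}|\xi''|^2 .
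$$
Multiplying by $S^{2/3}$, which is comparable to $\omega$ on $J\cup J'$, proves (2.11).

Write $D_\xi=D(\xi,\bar\xi)=\Re B^\circ(\xi,\bar\xi)$. Taking the imaginary part of $B^\circ(\xi,\eta)$ and using (2.10), we obtain
$$
\int\gamma\chi|\xi'|^2+\int_{x\ge2S}\frac{\kappa|\gamma|}x|\xi|^2\le|B^\circ(\xi,\eta)|+D_\xi^{1/2}\|\eta\|+o(1)\|\xi\|^2 .
$$
Together with (2.10) and (2.11), this yields
$$\|\xi\|^2\lesssim D_\xi+|B^\circ(\xi,\eta)|+D_\xi^{1/2}\|\xi\|+o(1)\|\xi\|^2 .$$
By Young's inequality, $\|\xi\|^2\lesssim|B^\circ(\xi,\bar\xi)|+|B^\circ(\xi,\eta)|$, which implies (2.9). ∎

From now on $x_0$ is fixed. We record three trace bounds for $\eta\in X$:
$$
|\eta'(x_0)|\lesssim\|\eta\|,\qquad|\eta(T)|\lesssim\|\eta\|,\qquad\sup_{[x_0,T]}|\eta|\lesssim\sqrt L\,\|\eta\| .\tag{2.12}
$$
The first is the Sobolev inequality on $[x_0,x_0+1]$. The second is trivial if $T=\Lambda$. If $T=1/\kappa$, then (2.1) and (2.6) give $\omega\gtrsim x$ on $[T/2,T]$, so
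$$\|\eta\|^2\gtrsim\int_{T/2}^T\big(T|\eta'|^2+T^{-1}|\eta|^2\big)\gtrsim|\eta(T)|^2 .$$
The third follows from the second and (2.7).

### 2.3. The response to a pressure gradient

Define $\xi_3,\xi_4\in X$ by
$$
B_\mu(\xi_3,\eta)=\eta(x_0),\qquad B_\mu(\xi_4,\eta)=\eta'(x_0)\qquad\text{for all }\eta\in X.\tag{2.13}
$$
The functions $\psi_j=y\xi_j$, $j=3,4$, are smooth solutions of (2.3) on $[x_0,\Lambda]$ and satisfy both wall conditions.

Without viscosity, and for $\kappa=0$, we would have $\xi_3'=-1/(i\gamma)$. We saturate this expression and cut it off at $T$. Let
$$d=\frac{c_0\,\omega(T)}{1+\rho T},\qquad \varphi(x)=\min\Big\{1,\frac{(T-x)_+}d\Big\}.$$
Since $|\omega'|+\omega/x\lesssim1+\rho x$, we can fix $c_0>0$ so that $d\le T/2$ and $\omega\approx\omega(T)$ on $[T-d,T]$. Define $\xi^{\rm app}\in X$ by
$$
\xi^{\rm app}(x)=\int_x^\Lambda\frac{\varphi(s)}{i\gamma(s)+s^{2/3}}\,ds .\tag{2.14}
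$$

**Proposition 2.4.** *Uniformly in $\mu$, we have $\|\xi_3-\xi^{\rm app}\|+\|\xi_4\|\lesssim1$. Moreover,*
$$
\xi_3(x_0)=\frac L{2i\varepsilon}+O(\sqrt L),\qquad \xi_4(x_0)=O(\sqrt L),\tag{2.15}
$$
$$
\int x^2|\xi_j''|^2+|\xi_j'|^2\lesssim1,\qquad j=3,4.\tag{2.16}
$$

*Proof.* The claims about $\xi_4$ follow from Proposition 2.3 and (2.12). Write $\zeta=\xi^{\rm app}$. It is supported in $[x_0,T]$, and $|\zeta'|\lesssim1/\omega\le x^{-2/3}$.

*Step 1: All terms in $\|\zeta\|^2$ except $\int\omega|\zeta'|^2$ are $O(1)$.* By (2.6) and (2.8),
$$
\int x^2|\zeta''|^2\lesssim\int\frac{x^2(1+\rho x)^2}{\omega^4}+\frac{T^2(1+\rho T)}{\omega(T)^3}\lesssim1,\qquad
\int\kappa x|\zeta'|^2\lesssim\kappa T^{2/3}\le1 .
$$
For $x\le T$ we have $\kappa^2\le\kappa\omega/x$, so only $\int(\kappa\omega/x)|\zeta|^2$ remains.

In case (a), $|\zeta|\lesssim\log(T/x)$, and this integral is $O(\kappa T)=O(1)$. In case (b), $|\zeta|\lesssim\log S$ for $x\le2S$ and $|\zeta|\lesssim S/x$ for $x\ge2S$. The integral is then $O\big(\kappa S\log^2S+\kappa S\log(1/\kappa)\big)$, which is bounded because $S\le4\kappa^{-1/2}$.

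*Step 2: The residual.* Since $\eta(x_0)=\eta(T)-\int_{x_0}^T\eta'$, Step 1 and (2.12) give
$$
B^\circ(\zeta,\eta)-\eta(x_0)=\int_{x_0}^T\Big(1-\varphi+\frac{\varphi\,x^{2/3}}{i\gamma+x^{2/3}}\Big)\eta'\,dx+O(\|\eta\|).
$$
By Cauchy–Schwarz and (2.8), the integral is bounded by a constant times
$$\Big(\frac d{\omega(T)}+\int\frac{x^{4/3}}{\omega^3}\Big)^{1/2}\|\eta\|\lesssim\|\eta\|.$$
Also, $\int x^{-2/3}e(\zeta)^2\lesssim1+\int x^{-4/3}\lesssim1$. Lemma 2.2 now gives $|B_\mu(\zeta,\eta)-\eta(x_0)|\lesssim\|\eta\|$. By Proposition 2.3, $\|\xi_3-\zeta\|\lesssim1$. This also proves (2.16).

*Step 3: The value at $x_0$.* By (2.12), it remains to show that $\zeta(x_0)=L/(2i\varepsilon)+O(1)$. Each of the following changes to the integral (2.14) costs $O(1)$:

- replacing $\varphi$ by the indicator of $[x_0,T]$, because $d/\omega(T)\lesssim1$;
- removing $J$, because $\omega\approx|J|$ there;
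- replacing the denominator by $i\gamma$ outside $J$, by the first term in (2.8).

A primitive of $2\varepsilon/\gamma$ is $G(x)=\log\big(x/|1-x/S|\big)$. We have $G(x_0)=O(1)$, and $G=\frac43\log S+O(1)$ at both endpoints of $J$. If $T\notin J$, then $G(T)=L+O(1)$. If $T\in J$, then $L=\frac43\log S+O(1)$. In either case the claim follows. ∎

## 3. The centre mode

### 3.1. Gluing framework

To prove Theorem 1.3, it suffices to consider an arbitrary sequence of parameters satisfying Assumption 1.2 with $M\to\infty$, and to establish the conclusion along a subsequence. Along such a sequence,
$$\Lambda\to\infty,\qquad L\to\infty,\qquad\rho\to0,\qquad\kappa L\to0 .$$
The last limit holds because $L\lesssim\log(1/\kappa)$. Set
$$\mu=\sigma/L,\qquad|\sigma|<Q+1 .$$

Equation (2.3) is a regular fourth-order equation on $(0,\Lambda]$. A solution is therefore determined by the vector
$$
Y[\psi]=\big(\xi/L,\ N,\ N',\ N''\big)\big|_{x=x_0}\in\mathbb C^4 .
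$$
We regard limits of such vectors as pairs $(a,n)$, where $a\in\mathbb C$ and $n$ is the solution of $(\mathcal An)'=0$ on $[0,\infty)$ with the given Cauchy data at $x_0$. Write $P$ for the constant $\mathcal An$. Since $\mathcal A$ has no singular point on $[0,\infty)$,
$$
\big(a,\ n(0),\ n'(0),\ P\big)\tag{3.1}
$$
is a fixed system of linear coordinates on $\mathbb C^4$.

We shall need Green's formula for $\mathcal A$. Integration of (1.5) gives
$$
(1+\varepsilon)h'(0)+2i\varepsilon h(0)=-i\varepsilon I_1 .\tag{3.2}
$$
Moreover, $h\,\mathcal An$ is the derivative of $\nu_0(hn'-h'n)+2\varepsilon hn/q_0$. If $(1+x)^{-2}(|n|+|n'|)\in L^2(0,\infty)$, this expression tends to zero along a sequence $x\to\infty$. If in addition $\mathcal An$ is bounded, we obtain
$$
\int_0^\infty h\,\mathcal An\,dx=-i\varepsilon I_1\,n(0)-(1+\varepsilon)h(0)\,n'(0).\tag{3.3}
$$

### 3.2. The inner solutions

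**Lemma 3.1.** *The solutions of (2.3) which are smooth at $x=0$ and vanish there form a two-dimensional space. It has a basis $\psi_1,\psi_2$, holomorphic in $\mu$, with*
$$\psi_1'(0)=1,\quad\mathcal P\psi_1(0)=0,\qquad\psi_2'(0)=0,\quad\mathcal P\psi_2(0)=1 .$$
*In the coordinates (3.1), uniformly in $\sigma$,*
$$
Y[L\psi_1]\to(1,\,i\sigma,\,0,\,0),\qquad Y[\psi_2]\to(0,\,0,\,0,\,1).\tag{3.4}
$$

*Proof.* Prescribe $\psi(0)=0$, $\psi'(0)=A$ and $\mathcal P\psi(0)=P_0$, and take $\Omega=\psi''$ as the unknown. For $\psi$ smooth at the origin, (2.3) is equivalent to
$$
\Omega(x)=\frac1{\nu x}\int_0^x\Big[P_0+\kappa\int_0^s\mathcal Q\psi-\frac{2\varepsilon s}q\Omega+iVN+\kappa(\nu\psi)'\Big]ds .\tag{3.5}
$$
Consider this equation on the rectangle $-1<\Re x<x_0+1$, $|\Im x|<1/4$, integrating along segments from $0$. There $q^{\pm1}$ and $\nu^{\pm1}$ are bounded.

When $A=P_0=0$, both $|\psi'(s)|$ and $|\psi(s)/s|$ are at most $\int_0^x|\Omega|\,|ds|$ for $s\in[0,x]$. Since $|s/x|\le1$, the right side of (3.5) is then bounded by $C\int_0^x|\Omega|\,|ds|$. Thus (3.5) is a Volterra equation. Its Neumann series converges uniformly for complex parameters $|\mu|\le1/2$, $|\kappa|\le1$, $|\rho|\le1$. The solution is holomorphic in $x$ and in the parameters, and it is unique among continuous functions on $[0,x_0]$. This proves the first two assertions.

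At $\mu=\kappa=0$, the function $\psi=x$ has $N=0$ and $\psi''=0$. It is therefore an exact solution with $\mathcal P\psi=0$, for every $\rho$. It follows that, with all $x$-derivatives on $[0,x_0]$,
$$
\psi_1=x+\mu\dot\psi+O(|\mu|^2+|\mu|\rho+\kappa),\tag{3.6}
$$
where $\dot\psi$ is a fixed function with $\dot\psi(0)=0$.

Let $N_1=y\psi_1'-\psi_1$. Then $\psi_1(x_0)/y(x_0)\to1$ and
$$
LN_1\to n:=\sigma\big(i+x\dot\psi'-\dot\psi\big),\qquad Lx\psi_1''\to n' .
$$
Thus $a=1$, $n(0)=i\sigma$ and $n'(0)=0$. Since $L\mathcal P\psi_1=O(\kappa L)\to0$, passing to the limit in (2.2) gives $\mathcal An=0$.

Similarly, $\psi_2$ converges to its value $\psi_*$ at $\mu=\kappa=\rho=0$. The limit of $Y[\psi_2]$ has $a=0$ and $n=x\psi_*'-\psi_*$, so that $n(0)=n'(0)=0$ and $\mathcal An=1$. ∎

### 3.3. The outer solutions

**Lemma 3.2.** *Along a subsequence, $Y[\psi_3]$ and $Y[\psi_4]$ converge locally uniformly in $\sigma$. For each $\sigma$, their limits form a basis of the plane $\{F_1=F_2=0\}$, where*
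$$
F_1=P-2i\varepsilon a,\qquad F_2=I_0P+i\varepsilon I_1n(0)+(1+\varepsilon)h(0)n'(0).
$$

*Proof.* Substitute $\psi=y\xi$, $\psi'=\xi+N/y$ and $\psi''=N'/y$ into (2.3). This gives a third-order equation for $N$ with a source term $O(\kappa)\xi$. On compact subsets of $[x_0,\infty)$, its coefficients converge to those of $(\mathcal An)'=0$.

For $\xi=\xi_3$ or $\xi_4$, Proposition 2.4 shows that the source is $O(\kappa L)\to0$ on compact sets and that $N$ is bounded in $L^2(x_0,x_0+1)$. For the limiting homogeneous equation, this $L^2$ norm is equivalent to the norm of the Cauchy data. By continuous dependence, the Cauchy data of $N$ are therefore bounded. Together with (2.15), this bounds $Y[\psi_3]$ and $Y[\psi_4]$ uniformly in $\sigma$. Montel's theorem gives a convergent subsequence.

Denote the limits by $(a_j,n_j)$. By continuous dependence again, $N_j\to n_j$ in $C^2_{\rm loc}[x_0,\infty)$. From (2.15),
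$$a_3=\frac1{2i\varepsilon},\qquad a_4=0 .$$
Let $\eta$ be smooth with compact support in $[x_0,\infty)$. The terms in (2.5) containing $\kappa$ are $O(\kappa L)$, so
$$
\begin{aligned}
B_\mu(\xi_j,\eta)&\to\int_{x_0}^\infty\nu_0n_j'\eta''-\Big[\frac{2\varepsilon}{q_0}n_j'-i\varepsilon\frac{2x+i}{q_0^2}n_j\Big]\eta'\,dx\\
&=P_j\,\eta(x_0)-(\nu_0n_j'\eta')(x_0).
\end{aligned}
$$
Comparison with (2.13) gives $P_3=1$, $P_4=0$ and $(\nu_0n_4')(x_0)=-1$. Hence the two limits are linearly independent, and both satisfy $F_1=0$.

By (2.16) and Fatou's lemma, $(1+x)^{-2}(|n_j|+|n_j'|)\in L^2(0,\infty)$. Formula (3.3) then gives $F_2=0$. Finally, $F_1$ and $F_2$ are linearly independent because $I_1\neq0$. ∎

### 3.4. The reduced equation

*Proof of Theorem 1.3.* By Lemma 3.2, $\psi_3$ and $\psi_4$ are eventually independent for all $|\sigma|\le Q$. They then span the two-dimensional space of solutions satisfying the wall conditions. By Lemmas 2.1 and 3.1, $\lambda=-ik+\sigma/(WL)$ is an eigenvalue exactly when
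$$
\Delta(\sigma):=\det\big(Y[L\psi_1],\,Y[\psi_2],\,Y[\psi_3],\,Y[\psi_4]\big)=0 .
$$
The functions $\Delta$ are holomorphic and converge locally uniformly. In the limit, the last two columns form a basis of $\{F_1=F_2=0\}$. The limit of $\Delta$ is therefore a nowhere vanishing holomorphic function times the determinant of $(F_1,F_2)$ on the first two columns. By (3.4), that determinant is
$$
\det\begin{pmatrix}-2i\varepsilon&1\\-\varepsilon I_1\sigma&I_0\end{pmatrix}=\varepsilon I_1\big(\sigma-\Gamma(\beta)\big).
$$
By Hurwitz's theorem, $\Delta$ eventually has exactly one zero in $|\sigma|\le Q$, and this zero tends to $\Gamma(\beta)$. ∎

### 3.5. Instability and the shape of the mode

Proposition 1.4 is proved in Appendix B.

*Proof of Theorem 1.1.* By Theorem 1.3 and Proposition 1.4, there is $M_1=M_1(\beta)\ge1$ such that Assumption 1.2 and $M\ge M_1$ imply the existence of an eigenvalue with
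$$\Re\lambda\ge\frac{\Re\Gamma(\beta)}{2WL}>0 .$$
Let $W\ge C(1+R)^{1/3}$ with $C\ge2M_1$, and choose $k=M_1(W+R)/W^2$. Then
$$
kW=M_1\Big(1+\frac RW\Big),\qquad\frac{kW^2}R=M_1\Big(1+\frac WR\Big),\qquad\frac kW\le\frac{2M_1}{C^2}\le\frac1{2M_1}.
$$
Hence $M_1\le M\le2M_1$, and $L$ is bounded in terms of $\beta$.

If Assumption 1.2(a) fails, then
$$
kW\le M_1\Big(1+\frac1{4(1-\beta)}\Big)\frac RW\le\frac{M_1}C\Big(1+\frac1{4(1-\beta)}\Big)R^{2/3}.
$$
So (b) holds when $C$ is large. Enlarging $C$ once more gives $\Re\lambda\ge1/(CW)$. ∎

*Proof of Corollary 1.5.* Here constants may depend on $k$ and $R$. As $W\to\infty$, case (a) holds, $M\to\infty$, $T\approx\Lambda$ and $L=\log W+O(1)$. This gives the eigenvalue.

Write the stream function as
$$\psi=c_1L\psi_1+c_2\psi_2=c_3\psi_3+c_4\psi_4 .$$
In the limiting system at $\sigma=\Gamma(\beta)$, the coordinates $a$ and $P$ give $c_2=c_3=2i\varepsilon c_1$. Every non-zero limiting solution therefore has $c_1\ne0$. We may thus normalize $c_1=1$, and then $c_2,c_3\to2i\varepsilon$ and $c_4=O(1)$.

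On $[0,x_0]$, (3.6) gives $\psi/(Lx)\to1$ uniformly. On $[x_0,\Lambda]$ we have
$$\xi^{\rm app}(x)=\frac{\log(\Lambda/x)}{2i\varepsilon}+O(1),\qquad \sup|\eta|\lesssim\sqrt L\,\|\eta\|\quad(\eta\in X).$$
Proposition 2.4 then gives $\psi/(Lx)=L^{-1}\log(\Lambda/x)+o(1)$ there. The result follows from (2.4) and $x=kWr^2$. ∎

## 4. Future questions

The number $0.999$ comes from the elementary estimates in Appendix B and is unlikely to be optimal. Theorem 1.3 reduces the corresponding question for the centre mode to the equation (1.5).

**(I)** Determine the set of $\beta$ for which $\Re\Gamma(\beta)>0$.

We have proved only one side of the numerically observed onset law.

**(II)** Show that there are no growing axisymmetric modes when $W\le c(1+R)^{1/3}$.

The Oldroyd-B model allows the polymers to stretch without limit, and the tension in our regime is very large.

**(III)** Determine how much finite extensibility or stress diffusion the creeping instability tolerates, and describe its nonlinear development.

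The logarithm $L$ reflects a velocity maximum at an isolated point of a two-dimensional cross-section. This feature does not depend on rotational symmetry.

**(IV)** Extend Theorem 1.1 to pipes of general cross-section.

## Appendix A. Derivation of the eigenvalue equation

We prove Lemma 2.1. A smooth, divergence-free, axisymmetric field without swirl has the form (2.4), with $\psi$ smooth in $x=\Lambda r^2$ and $\psi(0)=0$. The no-slip condition is $\psi(\Lambda)=\psi'(\Lambda)=0$.

Let $\mathsf A$ be the perturbation of $\mathsf C$. On a mode, $1+W(\partial_t+U\partial_z)$ acts as multiplication by
$$m=1+\mu-ix=-iq\ne0 .$$
The linearized constitutive law gives $\mathsf A_{r\phi}=\mathsf A_{\phi z}=0$. Using $\partial_ru+ikw=-u/r$, its other components are
$$
\begin{aligned}
m\mathsf A_{rr}&=2W\big(\partial_ru+ik\bar{\mathsf C}_{rz}u\big),\qquad m\mathsf A_{\phi\phi}=2Wu/r,\\
m\mathsf A_{rz}&=W\big(-2r\mathsf A_{rr}-u\,\partial_r\bar{\mathsf C}_{rz}-\bar{\mathsf C}_{rz}u/r+ik\bar{\mathsf C}_{zz}u+\partial_rw\big),\\
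m\mathsf A_{zz}&=W\big(-4r\mathsf A_{rz}-u\,\partial_r\bar{\mathsf C}_{zz}+2\bar{\mathsf C}_{rz}\partial_rw+2ik\bar{\mathsf C}_{zz}w\big).
\end{aligned}
$$
Write $\mathsf A_{rr}=\Lambda a_1$, $\mathsf A_{\phi\phi}=\Lambda a_2$, $\mathsf A_{rz}=\Lambda Wr\,a_3$ and $\mathsf A_{zz}=W^2a_4$. Then
$$
\begin{aligned}
ma_1&=-2i\psi'+i\psi/x-2\psi,\\
ma_2&=-i\psi/x,\\
ma_3&=-2a_1+2\psi''+4\psi+2(\kappa-i)\psi/x,\\
ma_4&=-4xa_3-8x\psi''+8i(2x+\kappa)\psi'+8i\psi .
\end{aligned}
$$
The $a_j$ are smooth in $x$, and $a_1(0)=a_2(0)$. Thus $\mathsf A$ is determined by $\psi$ and is smooth across the axis. Its divergence is
$$
(\operatorname{div}\mathsf A)_z=\Lambda W\big[2(xa_3)'+ia_4\big],\qquad
(\operatorname{div}\mathsf A)_r=\Lambda^2r\Big[2a_1'+\frac{a_1-a_2}x+ia_3\Big].
$$

Since $m'=-i$, we have
$$
2(xa_3)'+ia_4=\frac2{m^2}(m^2xa_3)'-\frac8m\big[ix\psi''+(2x+\kappa)\psi'+\psi\big],
$$
$$
m^2xa_3=2mx\psi''+4ix\psi'+\big[(4x-2i)(m+1)+2\kappa m\big]\psi .
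$$
Differentiating and using $m-1=-iy$, we find
$$
\frac14\big[2(xa_3)'+ia_4\big]=\Big(\frac{x\psi''}m\Big)'-\frac{2ix}m\psi''+i\frac{2x+i}{m^2}N-\kappa\Big(\frac\psi m\Big)' .\tag{A.1}
$$
In the radial component, the terms $\pm2ia_1/m$ coming from $2a_1'$ and $ia_3$ cancel. What remains is
$$
\frac i2\Big[2a_1'+\frac{a_1-a_2}x+ia_3\Big]=\frac1m\Big[\psi''-\frac{\kappa\psi}x-2i\psi'-2\psi\Big].\tag{A.2}
$$

The linearized axial and radial momentum equations are
$$
\begin{aligned}
-\frac{iR}WN+ikp&=4\beta\Lambda\big[(x\psi'')'-\kappa\psi'\big]+\frac{1-\beta}W(\operatorname{div}\mathsf A)_z,\\
-\frac{Rkr}{2W}\frac{y\psi}x+\partial_rp&=-2i\beta k\Lambda r\Big[\psi''-\frac{\kappa\psi}x\Big]+\frac{1-\beta}W(\operatorname{div}\mathsf A)_r .
\end{aligned}
$$
Set $p=-4i\beta W\Pi(x)$ and insert (A.1), (A.2) and $m=-iq$. The first equation becomes $\Pi=\mathcal P\psi$, and the second becomes $\Pi'=\kappa\mathcal Q\psi$. Every step is reversible, and $\psi=0$ forces $\mathsf A=0$ and $p=0$. ∎

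## Appendix B. The sign of the growth rate

We prove Proposition 1.4. Here $0<\varepsilon\le1/999$, so $\sqrt\varepsilon\le0.0317$. Integrals and $L^2$ norms are over $(0,\infty)$.

Define
$$
b(f,g)=\int\nu_0f'g'+\frac{2\varepsilon}{q_0}f'g+\varepsilon Zfg,\qquad
Z=\frac{2i}{q_0}-\frac1{q_0^2}=\frac{2+2ix}{1+x^2}+\frac{1-x^2+2ix}{(1+x^2)^2}.
$$
By (1.5), every smooth, rapidly decaying $g$ satisfies
$$
b(h,g)=-(1+\varepsilon)h'(0)g(0).\tag{B.1}
$$

*Step 1: Coercivity.* We have $\Re\nu_0+\Im\nu_0\ge1$ and
$$
\Re Z+\Im Z=\frac{2(1+x)}{1+x^2}+\frac{1+2x-x^2}{(1+x^2)^2}\ge\frac2{|q_0|}.
$$
For $x\le1$, this follows by dropping the second fraction, which is positive. For $x\ge1$, that fraction is at least $-1/(1+x^2)$, and $1+2x\ge2|q_0|$. Furthermore,
$$
\frac{2\sqrt2\,\varepsilon}{|q_0|}|f'||f|\le\sqrt\varepsilon\Big(|f'|^2+\frac{2\varepsilon}{|q_0|}|f|^2\Big).
$$
Adding the real and imaginary parts of $b(f,\bar f)$ therefore gives
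$$
\sqrt2\,|b(f,\bar f)|\ge(1-\sqrt\varepsilon)\|f'\|_{L^2}^2 .\tag{B.2}
$$
If $h(0)=0$, then (B.1) and (B.2) would give $h=0$. We may thus normalize $h(0)=1$.

*Step 2: Comparison with an exponential.* Let $\tau=e^{-3\varepsilon x}$. We claim that, if $g(0)=0$,
$$
\max\{|b(\tau,g)|,\,|b(g,\tau)|\}\le2.13\sqrt\varepsilon\,\|g'\|_{L^2}.\tag{B.3}
$$
Both expressions have the main part
$$
\int\tau'g'+\frac{2i\varepsilon x}{1+x^2}\tau g=\int(\tau'+2i\varepsilon\Theta)g',\qquad
\Theta(x)=\int_x^\infty\frac{s\,\tau(s)}{1+s^2}\,ds .
$$
Here $0\le\Theta(x)\le E_1(3\varepsilon x)$, where $E_1(x)=\int_1^\infty e^{-xs}s^{-1}\,ds$. By Fubini's theorem, $\int E_1^2=2\log2$. Since $\tau'$ and $\Theta$ are real,
$$
\|\tau'+2i\varepsilon\Theta\|_{L^2}^2\le\Big(\frac32+\frac83\log2\Big)\varepsilon\le1.83^2\,\varepsilon .
$$
The remaining terms are bounded by the following multiples of $\varepsilon\|g'\|_{L^2}$.

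- The rest of $Z$ has modulus at most $3/(1+x^2)$. Since $|g|\le\sqrt x\,\|g'\|_{L^2}$ and $\int\sqrt x/(1+x^2)=\pi/\sqrt2$, it contributes at most $6.67$.
- The term containing $\nu_0-1$ contributes at most $\|\tau'\|_{L^2}\le0.04$.
- The first-order term contributes at most $2\|1/q_0\|_{L^2}\le2.51$ to $b(g,\tau)$. By Hardy's inequality, it contributes at most $4\|\tau'\|_{L^2}\le0.16$ to $b(\tau,g)$.

These add up to less than $9.3$, and $9.3\sqrt\varepsilon\le0.3$. This proves (B.3).

Put $f=h-\tau$. By (B.1), $b(f,\bar f)=-b(\tau,\bar f)$. Estimates (B.2) and (B.3) now give
$$
\|f'\|_{L^2}\le3.12\sqrt\varepsilon\le0.1,\qquad|b(f,\tau)|\le6.7\,\varepsilon .\tag{B.4}
$$

*Step 3: Bounds on $I_1$.* By (3.2) and (B.1),
$$
i\varepsilon(I_1+2)=b(\tau,\tau)+b(f,\tau).\tag{B.5}
$$
The first two terms of $b(\tau,\tau)$ have non-negative imaginary parts. For the third, integration by parts gives
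$$
\int\frac{2x\,\tau^2}{1+x^2}=6\varepsilon\int e^{-6\varepsilon x}\log(1+x^2)\ge12\varepsilon\int e^{-6\varepsilon x}\log x=2\log\frac1{6\varepsilon}-2\gamma_E,
$$
where $\gamma_E<0.578$ is Euler's constant. Also, $\tau^2\ge1-6\varepsilon x$ gives
$$
\int\frac{2x\,\tau^2}{(1+x^2)^2}\ge1-3\pi\varepsilon .
$$
With (B.4) and (B.5), we obtain
$$
\Re I_1\ge2\log\frac1{6\varepsilon}-2\gamma_E+1-3\pi\varepsilon-2-6.7\ge2\log\frac1\varepsilon-12.5\ge1.3 .\tag{B.6}
$$

For an upper bound, splitting at $x=1$ and $x=1/(6\varepsilon)$ gives
$$\int\frac{\tau^2}{|q_0|}\le1+\log\frac1{6\varepsilon}+e^{-1}\le\log\frac1\varepsilon .$$
Hence $|b(\tau,\tau)|/\varepsilon\le\frac32(1+\varepsilon)+1+\frac\pi2+2\log(1/\varepsilon)$, and
$$
|I_1|\le2\log\frac1\varepsilon+13 .\tag{B.7}
$$

*Step 4: Conclusion.* For $n(x)=x$, direct calculation gives $\mathcal An=-2i\varepsilon-\varepsilon/q_0$. Formula (3.3) then yields
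$$2i\varepsilon I_0+\varepsilon\int\frac h{q_0}=1+\varepsilon .$$
Since $I_1=2\int h/q_0-i\int h/q_0^2$, it follows that
$$
\Gamma(\beta)=\frac{1+\delta}{\varepsilon I_1}-\frac12,\qquad\delta=\varepsilon-\frac{i\varepsilon}2\int\frac h{q_0^2}.\tag{B.8}
$$
By (B.4), $|h|\le1+0.1\sqrt x$, so $|\delta|\le2\varepsilon$. Therefore
$$
\varepsilon|I_1|^2\,\Re\Gamma(\beta)\ge\Re I_1-2\varepsilon|I_1|-\frac\varepsilon2|I_1|^2 .
$$
Replace $|I_1|$ on the right by the bound (B.7). The two subtracted terms then increase with $\varepsilon$ on $(0,1/999]$, and their sum at the endpoint is less than $0.42$. By (B.6), $\Re\Gamma(\beta)>0$.

Finally, (B.6) and (B.7) imply $I_1/(2\log(1/\varepsilon))\to1$ as $\varepsilon\to0$. The asymptotics of $\Gamma(\beta)$ follow from (B.8). ∎

## References

[1] D. Albritton and R. Beekie, *Sharp uniform-in-diffusivity mixing rates for passive scalars in parallel shear flows*, arXiv:2511.18536.

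[2] D. Albritton and W. S. Ożański, *Linear and nonlinear instability of vortex columns*, arXiv:2310.20674.

[3] J. Azaiez and G. M. Homsy, *Linear stability of free shear flow of viscoelastic liquids*, J. Fluid Mech. 268 (1994).

[4] R. Beekie, S. Chen and H. Jia, *Uniform vorticity depletion and inviscid damping for periodic shear flows in the high Reynolds number regime*, preprint (2024).

[5] H. A. Castillo Sánchez, M. R. Jovanović, S. Kumar, A. Morozov, V. Shankar, G. Subramanian and H. J. Wilson, *Understanding viscoelastic flow instabilities: Oldroyd-B and beyond*, J. Non-Newtonian Fluid Mech. 302 (2022).

[6] I. Chaudhary, P. Garg, G. Subramanian and V. Shankar, *Linear instability of viscoelastic pipe flow*, J. Fluid Mech. 908 (2021).

[7] M. Dong and M. Zhang, *Asymptotic study of linear instability in a viscoelastic pipe flow*, J. Fluid Mech. 935 (2022).

[8] P. Garg, I. Chaudhary, M. Khalid, V. Shankar and G. Subramanian, *Viscoelastic pipe flow is linearly unstable*, Phys. Rev. Lett. 121 (2018), 024502.

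[9] V. A. Gorodtsov and A. I. Leonov, *On a linear instability of a plane parallel Couette flow of viscoelastic fluid*, J. Appl. Math. Mech. 31 (1967).

[10] H. Jia, *Uniform linear inviscid damping and enhanced dissipation near monotonic shear flows in high Reynolds number regime (I): the whole space case*, J. Math. Fluid Mech. 25 (2023).

[11] R. R. Kerswell and J. Page, *Asymptotics of the centre-mode instability in viscoelastic channel flow: with and without inertia*, J. Fluid Mech. 991 (2024).

[12] M. Khalid, V. Shankar and G. Subramanian, *Continuous pathway between the elasto-inertial and elastic turbulent states in viscoelastic channel flow*, Phys. Rev. Lett. 127 (2021), 134502.

[13] R. G. Larson, E. S. G. Shaqfeh and S. J. Muller, *A purely elastic instability in Taylor–Couette flow*, J. Fluid Mech. 218 (1990).

[14] A. N. Morozov and W. van Saarloos, *An introductory essay on subcritical instabilities and the transition to turbulence in visco-elastic parallel shear flows*, Phys. Rep. 447 (2007).

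[15] F. W. J. Olver, *Asymptotics and Special Functions*, Academic Press, 1974.

[16] J. M. Rallison and E. J. Hinch, *Instability of a high-speed submerged elastic jet*, J. Fluid Mech. 288 (1995).

[17] M. Renardy, *A rigorous stability proof for plane Couette flow of an upper convected Maxwell fluid at zero Reynolds number*, Eur. J. Mech. B Fluids 11 (1992).
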